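# The Seneta–Heyde scaling at the mobility edge of the Anderson model on a tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model on the $K$-ary tree, for every $K\ge2$ and a class of analytic potential densities containing the Gaussian and Cauchy ones. The real Green function defines a multitype branching random walk, and a parameter $\kappa(E)$ measures its distance to the boundary case. We prove that localization holds exactly when $\kappa\le 0$, and that finitely many mobility edges separate pure point from absolutely continuous spectrum. As a mobility edge is approached, the local density of states multiplied by $\exp(\pi\sigma/\sqrt{2\kappa})$ converges in law to a positive fixed point of the boundary-case smoothing transform. This establishes the essential singularity predicted by Zirnbauer, Efetov, and Mirlin and Fyodorov.

*MSC.* 60J80, 60F05, 82B44.

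*Keywords.* Branching random walk, boundary case, Seneta–Heyde norming, smoothing transform, mobility edge.

## 1. Introduction

Let $\mathbb T$ be the tree with root $\varnothing$ in which every vertex has $K\ge2$ children, and let $A$ be its adjacency operator. Let $(\omega_x)$ be i.i.d. with density $\rho$. We study the operator $H=\omega-A$ on $\ell^2(\mathbb T)$. Writing $\langle v\rangle=(1+|v|^2)^{1/2}$, we assume throughout that

$$\rho>0\text{ on }\mathbb R,\text{ and }\rho\text{ extends holomorphically to a strip on which }|\rho(v)|\le C\langle v\rangle^{-2}.\tag{1.1}$$

Let $G(x,y;z)$ be the kernel of $(H-z)^{-1}$ and $\Gamma(z)=G(\varnothing,\varnothing;z)$. Removing the root gives, for $z=E+i\eta$,

$$\Gamma\overset{d}{=}\frac1{\omega-E-i\eta-\Gamma_1-\dots-\Gamma_K}.\tag{1.2}$$

Here and below, indexed variables are independent copies, independent of $\omega$. The local density of states is $\pi^{-1}\operatorname{Im}\Gamma(E+i0)$. The real counterpart of (1.2) is

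$$\xi\overset{d}{=}\frac1{\omega-E-\xi_1-\dots-\xi_K}.\tag{1.3}$$

Given a solution of (1.3), put $w=\omega-E-\xi_1-\dots-\xi_{K-1}$ and

$$T_af(b)=\mathbf E\Big[|w-b|^{-2a}f\Big(\frac1{w-b}\Big)\Big].\tag{1.4}$$

Section 2 shows that $T_a$ has a leading eigenvalue $\lambda(a)=\lambda(1-a)$, with a positive eigenfunction $f_a$. We set

$$\kappa=\log\big(K\lambda(\tfrac12)\big),\qquad \sigma^2=(\log\lambda)''(\tfrac12)\in(0,\infty).$$

These quantities describe a branching random walk. By Kolmogorov's extension theorem, there is a stationary family $(\xi_x)$ with

$$\xi_x=\Big(\omega_x-E-\sum_{y\text{ child of }x}\xi_y\Big)^{-1},\tag{1.5}$$

in which the variables of generation $n$ are i.i.d. and independent of $(\omega_y)_{|y|<n}$. Let $u(x)$ be the product of the $\xi_y$ along the path from $\varnothing$ to $x$, both ends included. Then $(H-E)u=\delta_\varnothing$ pointwise, and $V(x)=-\log|u(x)|$ is a branching random walk with types $\xi_x$. Moreover,

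$$\mathbf E\Big[f_a(\xi_\varnothing)\sum_{|x|=n}e^{-2aV(x)}\Big]=\text{const}\cdot(K\lambda(a))^n .$$

As $\lambda'(\frac12)=0$, the condition $\kappa=0$ says that this walk is in the *boundary case* of Biggins and Kyprianou [9].

For single-type walks in the boundary case, the additive martingale $\sum_{|x|=n}e^{-V(x)}$ tends to zero. Hu and Shi [15] found the order of its Seneta–Heyde norming. Aïdékon and Shi [4] proved that, multiplied by $n^{1/2}$, it converges to a positive fixed point of the smoothing transform.

In the Anderson model, $Y=\operatorname{Im}\Gamma$ satisfies $Y=|\Gamma|^2(\eta+Y_1+\dots+Y_K)$. This smoothing transform is nonlinear, because the weight $|\Gamma|^2$ depends on the $Y_i$. We ask when $Y$ vanishes as $\eta\downarrow0$, and what the Seneta–Heyde norming is at the threshold.

Abou-Chacra, Anderson and Thouless [1] predicted that the threshold is $\kappa=0$. Localization at large energies and delocalization at weak disorder are due to Aizenman [5] and Klein [17]. The closest rigorous results are the following two. Each holds under its own regularity assumptions on $\rho$, and neither is used in our proofs.

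**Theorem A** (Aizenman and Warzel [6]). *Let $\varphi(E)=\lim_{s\uparrow1}\lim_{|x|\to\infty}|x|^{-1}\log\mathbf E|G(\varnothing,x;E+i0)|^s$. For almost every $E$ with $\varphi(E)>-\log K$, we have $\operatorname{Im}\Gamma(E+i0)>0$ a.s. The spectrum is pure point in intervals where $\varphi<-\log K$.*

**Theorem B** (Aggarwal and Lopatto [3]). *For suitably scaled unbounded potentials and sufficiently large $K$, finitely many mobility edges separate intervals of pure point and of absolutely continuous spectrum.*

Bapst [8] had earlier located the threshold asymptotically for large $K$. These results do not describe the transition itself. Zirnbauer [22], Efetov [12] and Mirlin and Fyodorov [19] predicted a singularity of the form $\exp(-c|E-E_c|^{-1/2})$; see also Tikhonov and Mirlin [21]. Singularities of this form were proved for killed branching random walks by Gantert, Hu and Shi [14], and for the $\mathbb H^{2|2}$ model on trees by Poudevigne and Wildemann [20]. We know of no earlier proof for the Anderson model.

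Let $\mathscr L$ be the set of $E$ for which (1.3) has a solution with $\kappa\le0$, and let $\mathscr D=\mathbb R\setminus\mathscr L$.

**Theorem 1.1.** *Assume (1.1).*

*(i) If $E\in\mathscr L$, then a.s. $\sup_{\eta>0}\sum_x|G(\varnothing,x;E+i\eta)|^2<\infty$, and $\Gamma(E+i\eta)$ converges to a real limit whose law is the solution with $\kappa\le0$. If $E\in\mathscr D$, then*
$$\lim_{\delta\downarrow0}\limsup_{\eta\downarrow0}\mathbf P\{\operatorname{Im}\Gamma(E+i\eta)\le\delta\}=0.$$

*(ii) For $E$ in an open set $\mathscr O\supset\mathscr L$, the variable $\operatorname{Re}\Gamma(E+i\eta)+Z\operatorname{Im}\Gamma(E+i\eta)$, with $Z$ an independent standard Cauchy variable, converges in law to a solution of (1.3). Its parameters $\kappa(E)$ and $\sigma^2(E)$ are real analytic on $\mathscr O$, and $\mathscr L=\{E\in\mathscr O:\kappa(E)\le0\}$.*

*(iii) The set $\mathscr D$ is a finite union of bounded open intervals. Almost surely, the spectrum of $H$ is pure point in $\mathscr L$ and purely absolutely continuous in $\mathscr D$.*

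The endpoints of $\mathscr D$ are the mobility edges, and they are themselves localized. They exist whenever there is absolutely continuous spectrum, for instance at weak Gaussian disorder [17].

For $E\in\mathscr D$, let $\Gamma(E+i0)$ have any law that is a limit point of the laws of $\Gamma(E+i\eta)$ as $\eta\downarrow0$. For almost every $E$ this is the usual boundary value. The following is our main result.

**Theorem 1.2.** *Assume (1.1), and let $E_c$ be a mobility edge. As $E\to E_c$ in $\mathscr D$,*

$$\Big(\operatorname{Re}\Gamma(E+i0),\ \exp\Big(\frac{\pi\sigma(E)}{\sqrt{2\kappa(E)}}\Big)\operatorname{Im}\Gamma(E+i0)\Big)\longrightarrow(\xi,\mathscr Y)\quad\text{in law}.$$

*Here $\xi$ has the law of $\Gamma(E_c+i0)$, $0<\mathscr Y<\infty$ a.s., and*

$$(\xi,\mathscr Y)\overset d=\Big(\xi',\ \xi'^2\sum_{i=1}^K\mathscr Y_i\Big),\qquad \xi'=\frac1{\omega-E_c-\xi_1-\dots-\xi_K}.\tag{1.6}$$

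*Up to a constant multiple of $\mathscr Y$, this is the only solution of (1.6) with this first marginal, $\mathscr Y>0$, and $\mathbf E\mathscr Y^s<\infty$ for all $0<s<\frac12$.*

Since $\kappa$ is analytic, the transition is always of infinite order. If $\kappa'(E_c)\ne0$, the norming can be replaced by

$$\exp\Big(\frac{\pi\sigma(E_c)}{\sqrt{2|\kappa'(E_c)|\,|E-E_c|}}\Big),$$

with no power-law prefactor. We do not prove that the zeros of $\kappa$ are simple, and (1.1) excludes bounded potentials.

Here is an outline of the argument. Replacing a complex number by a Cauchy variable with that parameter turns a solution of (1.2) into a solution of (1.3); this observation goes back to Miller and Derrida [18]. We keep the two solutions coupled and obtain an exact identity for each exponent $a$, which we call the sum rule.

For real $a<\frac12$, the sum rule gives tightness of $Y/m$ for some scale $m$, by an argument in the spirit of Dekking and Host [11]. For the complex exponent $a=\frac12+it$ with $K\lambda(a)=1$, it forces $\sin(t\log m)=O(t)$. A barrier argument then shows that $t\log(1/m)$ is close to the first positive zero of the sine. The role of complex exponents was understood in the physics literature cited above.

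The paper is organized as follows.

- Section 2 studies $T_a$ and its eigenfunctions.
- Section 3 proves the sum rule and tightness.
- Section 4 determines the scale of $\operatorname{Im}\Gamma$.
- Sections 5 and 6 prove Theorems 1.1 and 1.2.
- Section 7 lists some questions.

Energies range over a fixed compact interval, and $\eta\in[0,1]$. The constants $c,C$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $K$, $\rho$ and this interval. The variables $Z,Z_0,Z_1,\dots$ are independent standard Cauchy variables, and $\mathbb H$ is the open upper half-plane.

## 2. A one-dimensional transfer operator

### 2.1. The real equation

A *real solution* at $(E,\eta)$ is a law satisfying (1.3) with $\omega$ replaced by $\omega-\eta Z_0$. We make the same replacement in $w$, and thus in $T_a$. Let $q$, $\bar q$ and $p$ be the densities of $w$, $w-\xi_K$ and $\xi$. With

$$J_af(v)=|v|^{-2a}f(1/v),\qquad Qf(b)=\int q(b+v)f(v)\,dv,$$

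we have $T_a=QJ_a$ and $p=J_1\bar q$. Let $\mathscr X$ be the Banach space with norm $\|\langle\cdot\rangle^2f\|_\infty$. The map $J_1$ is an isometry of $\mathscr X$.

**Lemma 2.1.** *We have $q\asymp\bar q\asymp p\asymp\langle\cdot\rangle^{-2}$ and $|q'|\lesssim\langle\cdot\rangle^{-2}$. The real solutions form a tight family. If a sequence of them converges weakly and $(E,\eta)$ converges, then the limit is a real solution, and $p$ and $q$ converge in $\mathscr X$.*

*Proof.* Let $\mathscr A$ be the space of signed measures with finite norm $\sup_{k\in\mathbb Z}\langle k\rangle^2|\mu|([k,k+1))$. Convolution is bounded from $\mathscr A\times\mathscr A$ to $\mathscr A$, and from $\mathscr X\times\mathscr A$ to $\mathscr X$.

Since $\bar q\le\|\rho\|_\infty$, we have $p(b)\le\|\rho\|_\infty b^{-2}$. So the laws of $\xi$, like those of $\eta Z_0$, are bounded in $\mathscr A$. As $\rho,\rho'\in\mathscr X$, the upper bounds follow.

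By tightness and positivity of $\rho$, $\bar q\ge c$ on $[-1,1]$. Hence $p(b)\ge cb^{-2}$ for $|b|\ge1$. Each of $w$ and $w-\xi_K$ is the sum of $-\xi_1$ and an independent variable whose density is at least $c$ on $[-3,3]$. This gives the lower bounds.

Under weak convergence, $\bar q$ converges locally uniformly, so $p$ converges in $\mathscr A$. The density of $\omega-E-\eta Z_0$ is continuous in $(E,\eta)$ with values in $\mathscr X$, because $\rho,\rho'\in\mathscr X$. Therefore $q$, $\bar q$ and $p=J_1\bar q$ converge in $\mathscr X$. $\square$

### 2.2. The leading eigenvalue

Write $f=\langle\cdot\rangle^{-2a}F$. Then $T_a$ becomes

$$\widetilde T_aF(b)=\int q(b+v)\Big(\frac{\langle b\rangle}{\langle v\rangle}\Big)^{2a}F(1/v)\,dv.\tag{2.1}$$

For $0\le a\le1$, we have $\int\langle b+v\rangle^{-2}\langle v\rangle^{-2a}dv\asymp\langle b\rangle^{-2a}$. So $\widetilde T_a$ is bounded on $L^\infty$, is bounded and linear in $q\in\mathscr X$, and is holomorphic in $0<\operatorname{Re}a<1$. Let $\varpi$ be the law of $Z$.

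**Lemma 2.2.** *(i) For $a\in[\frac14,\frac34]$, $T_a$ has a simple leading eigenvalue $\lambda(a)\asymp1$. Its eigenfunction is $f_a=\langle\cdot\rangle^{-2a}F_a$, with $F_a\asymp1$ and $\int F_a\,d\varpi=1$. Both $\lambda(a)$ and $F_a$ extend to bounded holomorphic functions on a fixed complex neighborhood of this interval, and they are analytic in $q\in\mathscr X$. The operator $\widetilde T_1^4$ is compact.*

*(ii) We have $\lambda(a)=\lambda(1-a)$, and $(\log\lambda)''\asymp1$ on $[\frac14,\frac34]$.*

*(iii) The functions $F_{1/2}$ are equicontinuous on the circle $\mathbb R\cup\{\infty\}$.*

*Proof.* (i) For $a\in[0,1]$, the kernel of $\widetilde T_a^2$ with respect to $\varpi$, at the point $(b,1/v')$, is

$$\pi\langle b\rangle^{2a}\langle v'\rangle^{2-2a}\int q(b+v)\,q(v'+1/v)\,|v|^{-2a}dv\ \asymp\ \langle v'\rangle^{-2a}+\langle b\rangle^{2a-2}.\tag{2.2}$$

The two terms come from $|v|\ge1$ and $|v|\le1$. Hence the kernel of $\widetilde T_a^4$ lies between two positive constants. Birkhoff's theorem [10] gives a simple leading eigenvalue and a spectral gap, with constants depending only on these bounds. Perturbation theory for isolated simple eigenvalues [16] gives the analytic dependence.

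By (2.2), $\widetilde T_1^2$ is compact on $L^2(\varpi)$ and bounded from $L^2(\varpi)$ to $L^\infty$. So $\widetilde T_1^4$ is compact on $L^\infty$.

(ii) For the pairing $\int fg\,db$, the operator $Q$ is symmetric and $J_a$ has transpose $J_{1-a}$. Computing $\int(T_af_a)(J_{1-a}f_{1-a})$ in two ways gives $\lambda(a)=\lambda(1-a)$.

Let $(X_n)$ be the stationary Markov chain with transition operator $F\mapsto\widetilde T_a(F_aF)/(\lambda(a)F_a)$, and put

$$A_n=\sum_{j=1}^n2\log\frac{\langle X_{j-1}\rangle}{\langle1/X_j\rangle}.\tag{2.3}$$

By (i), $\log\mathbf Ee^{\zeta A_n}=n\log(\lambda(a+\zeta)/\lambda(a))+O(1)$ for small complex $\zeta$. Thus $\operatorname{Var}A_n=n(\log\lambda)''(a)+O(1)$.

Given the states at even times, those at odd times are independent, and $X_{2j+1}$ enters $A_n$ through $\log X_{2j+1}^2$. The event $\{|X_{2j}|\le1\le|X_{2j+2}|\}$ has probability at least $c$. On it, the integrand in (2.2) shows that $\log X_{2j+1}^2$ has conditional variance at least $c$. Hence $(\log\lambda)''\ge c$. The upper bound follows from (i).

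(iii) By (2.1) and the bound on $q'$, the functions $F_{1/2}$ are uniformly locally Lipschitz on $\mathbb R$. As $|b|\to\infty$, the measure $q(b+v)\langle b\rangle\langle v\rangle^{-1}dv$ has mass tending to $1$ and concentrates on $|v|\ge|b|/2$. So $F_{1/2}(b)\to F_{1/2}(0)/\lambda(\frac12)$, uniformly over solutions. $\square$

In particular, for small real $t$ the eigenvalue $\lambda(\frac12+it)$ is real, and

$$\log\big(K\lambda(\tfrac12+it)\big)=\kappa-\tfrac12\sigma^2t^2+O(t^4).\tag{2.4}$$

### 2.3. Eigenfunctions on the half-plane

For $z=b+iy\in\overline{\mathbb H}$, let $\mathrm{Cauchy}(z)$ be the law of $\xi=b+yZ$. Put $R(z,\xi)=|z-\xi|^2/y=y(1+Z^2)$, with $R=0$ if $y=0$.

Cauchy parameters add under convolution. For real $v$, the map $\gamma(z)=1/(v-z)$ sends $\mathrm{Cauchy}(z)$ to $\mathrm{Cauchy}(\gamma(z))$, and

$$R(\gamma(z),\gamma(\xi))=\gamma(\xi)^2R(z,\xi).\tag{2.5}$$

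Define

$$\psi_a(z)=\mathbf E[R(z,\xi)^af_a(\xi)],\qquad\psi=\psi_{1/2},\qquad\mathscr TF(z)=\mathbf EF\Big(\frac1{w-z}\Big),$$

and set $h(z)=y/|z+i|^2\le\min(y,\frac14)$ and $r(z)=\log(1/h(z))$. Note that $h(1/(v-z))=h(z-v)$.

**Lemma 2.3.** *(i) The function $\psi_a$ is bounded, $\mathscr T\psi_a=\lambda(a)\psi_a$, and $\mathscr Th\lesssim h$.*

*(ii) We have $\psi\asymp h^{1/2}r$. For $a=\frac12+it$ with $t$ small, $|\psi_a|+|\nabla\psi_a|\lesssim\psi$, where $\nabla$ is the hyperbolic gradient.*

*(iii) As $t\downarrow0$, $\psi_{1/2+it}/\psi\to1$ uniformly on compact subsets of $\mathbb H$, and*
$$\frac{\psi_{1/2+it}}{\psi}-\frac{\sin(tr)}{tr}\to0\quad\text{uniformly on }\{\pi\le tr\le2\pi\}.$$

*Proof.* The eigenvalue equation follows from (2.5). The bound on $\mathscr Th$ follows from $q\lesssim\langle\cdot\rangle^{-2}$ and the semigroup property of the Poisson kernel.

Map $\mathbb H$ to the unit disc by $(z-i)/(z+i)=\varrho e^{i\alpha_0}$, so that $1-\varrho^2=4h$. Then

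$$\psi_a(z)=\int_{-\pi}^{\pi}\Pi(\alpha)^{1-a}F_a(\alpha_0+\alpha)\frac{d\alpha}{2\pi},\qquad\Pi(\alpha)=\frac{1-\varrho^2}{|\varrho-e^{i\alpha}|^2}\asymp\frac h{h^2+\alpha^2}.$$

The logarithm of a Poisson kernel has hyperbolic gradient of length one. This gives boundedness, (ii), and the first part of (iii).

Now let $r\to\infty$ with $tr\le2\pi$. For $|\alpha|=e^{-s}$ with $\sqrt r\le s\le r-\sqrt r$, we have $\Pi=(4+o(1))h/\alpha^2$. For these angles, Lemma 2.2 gives $F_a(\alpha_0+\alpha)=F_{1/2}(\alpha_0)+o(1)$. The other angles contribute $O(h^{1/2}r^{1/2})$. Therefore

$$\psi_{1/2+it}(z)=\frac2\pi h^{1/2}F_{1/2}(\alpha_0)\int_0^re^{it(r-2s)}ds+o(h^{1/2}r).$$

The integral is $\sin(tr)/t$, and equals $r$ when $t=0$. $\square$

## 3. Cauchy averaging and the sum rule

A *complex solution* at $(E,\eta)$ is a law on $\overline{\mathbb H}$ satisfying (1.2). Every complex solution satisfies

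$$\mathbf P\{|\Gamma|>v\}+\mathbf P\{|\Gamma|<1/v\}\lesssim1/v,\qquad v\ge1.\tag{3.1}$$

The first bound holds because $\rho$ is bounded, and the second then follows from (1.2). So the complex solutions are tight, and their weak limits are complex solutions.

Let $\Gamma_1,\dots,\Gamma_K$ be independent copies of a complex solution, and put $\Gamma_0=i\eta$. For $0\le j\le K$, set

$$Y_j=\operatorname{Im}\Gamma_j,\qquad\xi_j=\operatorname{Re}\Gamma_j+Y_jZ_j,\qquad R_j=R(\Gamma_j,\xi_j).$$

Let $\widehat\Gamma,\widehat Y,\widehat\xi$ be the sums over $0\le j\le K$ of the $\Gamma_j,Y_j,\xi_j$. Put $\widehat R=R(\widehat\Gamma,\widehat\xi)$, and

$$\Gamma=(\omega-E-\widehat\Gamma)^{-1},\qquad\xi=(\omega-E-\widehat\xi)^{-1}.$$

Given $\omega$ and the $\Gamma_j$, the variable $\xi$ has law $\mathrm{Cauchy}(\Gamma)$. So $(\Gamma,\xi)$ has the law of $(\Gamma_1,\xi_1)$, and the law of $\xi$ is a real solution. We call it the *projection* of the complex solution, and use it to define $\lambda$, $\kappa$, $\sigma$ and $f_a$.

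By the Cauchy–Schwarz inequality,

$$\widehat R=\frac{|\sum_j(\Gamma_j-\xi_j)|^2}{\sum_jY_j}\le R_0+R_1+\dots+R_K.\tag{3.2}$$

Finally, let $g_a(b)=\int\rho(E+b+v)J_af_a(v)\,dv$. By (1.1) and Lemma 2.2,

$$|g_a|+|g_a'|\lesssim\langle\cdot\rangle^{-2\operatorname{Re}a},\qquad g_a\asymp\langle\cdot\rangle^{-2a}\ \ (a\text{ real}),\qquad|g_{1/2+it}-g_{1/2}|\lesssim|t|.\tag{3.3}$$

**Proposition 3.1** (sum rule). *Let $M(a)=\mathbf E\psi_a(\Gamma)$. Then $M(a)=\mathbf E[g_a(\widehat\xi)\widehat R^a]$, and*

$$(K\lambda(a)-1)M(a)=\mathbf E\Big[g_a(\widehat\xi)\Big(\sum_{j=1}^KR_j^a-\widehat R^a\Big)\Big].\tag{3.4}$$

*Proof.* By (2.5), $R(\Gamma,\xi)=\xi^2\widehat R$. Averaging over $\omega$ gives the first formula. For $j\ge1$, averaging over everything except $(\Gamma_j,\xi_j)$ gives

$$\mathbf E[g_a(\widehat\xi)R_j^a]=\mathbf E[R_j^a\,T_af_a(\xi_j)]=\lambda(a)M(a).$$

All these expectations converge absolutely, since $\psi_{\operatorname{Re}a}$ is bounded. $\square$

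We measure the size of $Y=\operatorname{Im}\Gamma$ by

$$m=(\mathbf EY^{2/5})^{5/2}.$$

From (3.1) and $Y\ge\eta|\Gamma|^2$, we get $\eta\lesssim m\lesssim1$.

**Lemma 3.2.** *Over all complex solutions with $\kappa\ge0$ and $m>0$, the variables $\log(Y/m)$ are tight. Moreover, $\mathbf EY^s\le C_sm^s$ for $\frac25\le s<\frac12$.*

*Proof.* Fix $s\in[\frac25,\frac12)$. In this proof the constants may depend on $s$. By Lemma 2.2(ii), $K\lambda(s)-1\ge c$. By (3.2), $\sum_{j=0}^KR_j^s-\widehat R^s\ge0$. Since $g_s$ is bounded and $\mathbf E(1+Z^2)^s<\infty$, (3.4) gives

$$M(s)\lesssim\mathbf E\Big[\sum_{j=0}^KY_j^s-\widehat Y^s\Big]\lesssim\eta^s+\mathbf E\min(Y_1,Y_2)^s.$$

In the other direction, restricting to $|\widehat\xi-\operatorname{Re}\widehat\Gamma|\le\widehat Y$ gives $M(s)\gtrsim\mathbf Eh(\widehat\Gamma)^s$. Also $\mathbf E|\omega-E-z|^{-2s}\lesssim|z+i|^{-2s}$ on $\overline{\mathbb H}$, so $\mathbf EY^s\lesssim\mathbf Eh(\widehat\Gamma)^s$. Thus

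$$\mathbf EY^s\le C\big(\eta^s+\mathbf E\min(Y_1,Y_2)^s\big).\tag{3.5}$$

Since $\mathbf P\{\min(Y_1,Y_2)>vm\}\le v^{-4/5}$, the moment bound follows.

Take $s=\frac25$. For every $\varepsilon>0$,

$$\mathbf E\min(Y_1,Y_2)^s=\int_0^\infty\mathbf P\{Y^s>v\}^2dv\le\varepsilon m^s+m^s\,\mathbf P\{Y^s>\varepsilon m^s\}.$$

So (3.5) implies that either $\eta\gtrsim m$ or $\mathbf P\{Y>cm\}\ge c$. In the first case the second conclusion also holds, because $Y\ge\eta|\Gamma|^2$.

Finally, $Y\ge|\Gamma|^2\max_jY_j$ and (3.1) give

$$\mathbf P\{Y\le\theta\delta m\}\le C\theta^{1/2}+\mathbf P\{Y\le\delta m\}^K.$$

Fix a small $\theta$ and iterate from $\delta=c$. After a number of steps depending only on $\theta$, the probability is at most $2C\theta^{1/2}$. The upper tail is controlled by Markov's inequality. $\square$

## 4. The scale of the imaginary part

### 4.1. A barrier argument

**Proposition 4.1.** *There is $t_1>0$ with the following property. If a complex solution has $m>0$, and $t\in(0,t_1]$ satisfies $K\lambda(\frac12+it)\ge1$, then*
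$$m\gtrsim t^{17}e^{-5\pi/(4t)}.$$

*Proof.* We first build a subsolution. Put $r_1=5\pi/(4t)$, $r_2=3\pi/(2t)$ and

$$U=\operatorname{Re}\psi_{1/2+it}+\tfrac1{10}\psi,\qquad\Psi=U^+\mathbf 1_{\{r\le r_1\}},\qquad D=\{\Psi>0\}.$$

By Lemma 2.3(iii), $U<0$ on $\{r_1\le r\le r_2\}$ when $t$ is small. It follows that $\Psi\ge U-Cr_2e^{-r_2/2}$ everywhere. It also follows that

$$\Psi(z')\ge\Psi(z)-C\varepsilon\psi(z)\quad\text{if the hyperbolic distance from $z$ to $z'$ is at most }\varepsilon\le1.\tag{4.1}$$

We have

$$\mathscr TU=\lambda(\tfrac12+it)U+\tfrac1{10}\big(\lambda(\tfrac12)-\lambda(\tfrac12+it)\big)\psi.$$

On $D$ we have $\psi\gtrsim e^{-r_1/2}$, and $r_2e^{-(r_2-r_1)/2}=o(t^2)$. With (2.4), this gives

$$K\mathscr T\Psi\ge\Psi+ct^2\psi\quad\text{on }D.\tag{4.2}$$

Next we check that $\mathbf P\{\Gamma\in D\}>0$. Suppose $z$ is in the support of $\Gamma$, with height $y=\operatorname{Im}z>0$. Since $\rho>0$, the support contains $1/(v-i\eta-Kz)$ for every real $v$. These points take all heights in $(0,1/(\eta+Ky)]$. So the support contains points of arbitrarily small positive height, then a point of height $1/K$, and then the point $i/(1+\eta)$. For small $t$, this point lies in the open set $D$.

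We now compare the linear and the nonlinear recursions. For $1\le j\le K$, put

$$w_j=\omega-E-(\widehat\xi-\xi_j),\qquad\zeta_j=\sum_{0\le k\le K,\,k\ne j}(\Gamma_k-\xi_k),\qquad\Gamma_j'=\frac1{w_j-\Gamma_j}.$$

The pair $(w_j,\zeta_j)$ is independent of $\Gamma_j$, the variable $w_j$ has density $q$, and $\Gamma=1/(w_j-\Gamma_j-\zeta_j)$.

Let $\varepsilon\in(0,1)$ and $B_j=\{|\zeta_j|>\varepsilon e^{-r_1}\}$. Points of $D$ have height at least $e^{-r_1}$, and $\operatorname{Im}\zeta_j\ge Y_k$ for $k\ne j$. So the events $\{\Gamma_j\in D\}\setminus B_j$ are disjoint. On the $j$th one, $\Gamma$ is within hyperbolic distance $\varepsilon$ of $\Gamma_j'$. By (4.1),

$$\mathbf E\Psi(\Gamma)\ge K\,\mathbf E\big[\mathscr T\Psi(\Gamma_1)-C\varepsilon\mathscr T\psi(\Gamma_1);\,\Gamma_1\in D\big]-K\,\mathbf E\big[\Psi(\Gamma_1');\,\Gamma_1\in D,\,B_1\big].$$

We have $\Psi^2\lesssim t^{-2}h$ and $\mathscr Th\lesssim h\lesssim\psi^2$. By the Cauchy–Schwarz inequality given $\Gamma_1$, the last expectation is at most $Ct^{-1}\mathbf P(B_1)^{1/2}\mathbf E[\psi(\Gamma);\Gamma\in D]$. Using (4.2), we obtain

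$$0\ge\big(ct^2-C\varepsilon-Ct^{-1}\mathbf P(B_1)^{1/2}\big)\,\mathbf E[\psi(\Gamma);\Gamma\in D].$$

Take $\varepsilon$ to be a small multiple of $t^2$. Then $\mathbf P(B_1)\gtrsim t^6$. On the other hand, $\mathbf E|\zeta_1|^{2/5}\lesssim m^{2/5}$, so $\mathbf P(B_1)\lesssim(me^{r_1}/\varepsilon)^{2/5}$. The proposition follows. $\square$

### 4.2. The sum rule at a complex exponent

For small $\kappa>0$, (2.4) gives a unique small $t=t_*>0$ with $K\lambda(\frac12+it_*)=1$. It satisfies

$$\frac\pi{t_*}=\frac{\pi\sigma}{\sqrt{2\kappa}}+O(\kappa^{1/2}).\tag{4.3}$$

**Proposition 4.2.** *There is $\kappa_0>0$ such that every complex solution with $\eta=0$, $m>0$ and $0<\kappa\le\kappa_0$ satisfies $m\asymp e^{-\pi/t_*}$.*

For a function $\chi$ and a vector $\mathbf u\in(0,\infty)^K$, write

$$\Delta\chi(\mathbf u)=\sum_j\chi(u_j)-\chi\Big(\sum_ju_j\Big),$$

and let $u_{(2)}$ be the second largest coordinate. If $|\chi(u)|+u|\chi'(u)|\lesssim u^{1/2}(1+|\log u|)$, then

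$$|\Delta\chi(\mathbf u)|\lesssim u_{(2)}^{1/2}(1+|\log u_{(2)}|).\tag{4.4}$$

To see this, apply the mean value theorem between the largest coordinate and the sum, and bound the remaining terms directly.

Let $N(\mathbf u)$ denote $\Delta\chi(\mathbf u)$ for $\chi(u)=u^{1/2}$. Then $N(\mathbf u)\asymp u_{(2)}^{1/2}$.

*Proof of Proposition 4.2.* Write $t=t_*$, $a=\frac12+it$ and $g=g_a$. By Lemma 3.2, $Y>0$ a.s. Define

$$\mathscr G(b,y)=\pi\,\mathbf E\big[(y(1+Z^2))^ag(b+yZ)\big]=\int\Big(\frac y{y^2+v^2}\Big)^{1-a}g(b+v)\,dv.$$

By (3.3) and the estimate of Lemma 2.3(ii),

$$|\mathscr G|+|\partial_b\mathscr G|+y|\partial_y\mathscr G|\lesssim\min(1,y^{2/5}).\tag{4.5}$$

Let $\widehat b=\operatorname{Re}\widehat\Gamma$. Given the $\Gamma_k$, the mean of $\pi g(\widehat\xi)\widehat R^a$ is $\mathscr G(\widehat b,\widehat Y)$. The mean of $\pi g(\widehat\xi)R_j^a$ is the average over $Z$ of $\mathscr G(\widehat b+(\widehat Y-Y_j)Z,Y_j)$. By (4.5), this average differs from $\mathscr G(\widehat b,Y_j)$ by $O(Y_j^{2/5}(\widehat Y-Y_j)^{2/5})$. Since $K\lambda(a)=1$, the sum rule becomes

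$$\mathbf E\Big[\sum_{j=1}^K\mathscr G(\widehat b,Y_j)-\mathscr G(\widehat b,\widehat Y)\Big]=O(m^{4/5}).\tag{4.6}$$

For $y\le1$, separating $g(b)\mathbf 1_{\{|v|\le1\}}$ from $g(b+v)$ gives

$$\mathscr G(b,y)=2g(b)y^{1/2}\frac{\sin(t\log(1/y))}t+2g(b)y^a\beta(y)+y^{1-a}\int\frac{g(b+v)-g(b)\mathbf 1_{\{|v|\le1\}}}{(y^2+v^2)^{1-a}}\,dv,\tag{4.7}$$

where

$$\beta(y)=\int_0^{1/y}\big[(1+v^2)^{a-1}-v^{2a-2}\mathbf 1_{\{v\ge1\}}\big]dv.$$

By (3.3), the numerator in (4.7), divided by $|v|$, has bounded $L^1$ norm. So the last two terms of (4.7), and their images under $y\partial_y$, are $O(y^{1/2})$ uniformly in $b$.

Combining this with (4.5) for $y\ge1$, we obtain, for any scale $m'\lesssim1$ and all $u>0$,

$$\mathscr G(b,m'u)=m'^{1/2}\Big[2g(b)\frac{\sin(t\log(1/m'))}t\,u^{1/2}+\chi(b,u)\Big],\tag{4.8}$$

where $|\chi|+u|\partial_u\chi|\lesssim u^{1/2}(1+|\log u|)$.

Take $m'=m$, $u_j=Y_j/m$ and $L=\log(1/m)$. Since $\mathbf P\{u_{(2)}>v\}\lesssim v^{-4/5}$, the right-hand side of (4.4) has bounded mean. Insert (4.8) in (4.6), and use $g=g_{1/2}+O(t)$. This gives

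$$\frac{\sin(tL)}t\,\mathbf E\big[g_{1/2}(\widehat b)N(\mathbf u)\big]=O(1).$$

The expectation is bounded below, by (3.1), (3.3) and Lemma 3.2. Hence $L=k\pi/t+O(1)$ for some integer $k$.

For small $\kappa$, Proposition 4.1 gives $k\le1$. For the other direction, use (3.4) at $a=\frac12$, together with (3.2) and Lemma 3.2:

$$\kappa\gtrsim(e^\kappa-1)M(\tfrac12)\gtrsim\mathbf E\big[g_{1/2}(\widehat\xi)\min(Y_1,Y_2)^{1/2}\big]\gtrsim m^{1/2}.$$

So $L\to\infty$ as $\kappa\to0$, and $k\ge1$. $\square$

## 5. Proof of Theorem 1.1

### 5.1. Localization and delocalization

Let $E\in\mathscr L$, and take the family (1.5) built from a solution with $\kappa\le0$. Put $S_n=\sum_{|x|<n}u(x)^2$, and let $S_{n,j}$ be its analogue for the subtree of the $j$th child of the root. Then

$$S_{n+1}=\xi_\varnothing^2\Big(1+\sum_jS_{n,j}\Big).$$

Let $M_n=\mathbf E[f_{1/2}(\xi_\varnothing)S_n^{1/2}]$. As in Proposition 3.1,

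$$M_{n+1}=\mathbf E\Big[g_{1/2}(\widehat\xi)\Big(1+\sum_jS_{n,j}\Big)^{1/2}\Big],\qquad e^\kappa M_n=\mathbf E\Big[g_{1/2}(\widehat\xi)\sum_jS_{n,j}^{1/2}\Big].$$

By induction every $M_n$ is finite. Since $M_{n+1}\ge M_n\ge e^\kappa M_n$, we get

$$\mathbf E\Big[g_{1/2}(\widehat\xi)\Big(\sum_jS_{n,j}^{1/2}-\Big(1+\sum_jS_{n,j}\Big)^{1/2}\Big)\Big]\le0.$$

The integrand is bounded below, and it tends to $+\infty$ on $\{S_{\infty,1}=S_{\infty,2}=\infty\}$. By Fatou's lemma and independence, $S_\infty<\infty$ a.s.

Thus $u\in\ell^2$, and $(H-E)u=\delta_\varnothing$ shows that $u$ is in the domain of $H$. By the spectral theorem, $(H-E-i\eta)^{-1}\delta_\varnothing$ has norm at most $\|u\|$. It converges to $u$ minus the projection of $u$ on $\ker(H-E)$. This kernel is orthogonal to $\delta_\varnothing$, so $\Gamma(E+i\eta)\to u(\varnothing)=\xi_\varnothing$ a.s.

Now let $E\in\mathscr D$. By Lemmas 2.1 and 2.2(i), the parameter $\kappa$ of the law of $\Gamma(E+i\eta)$ stays above a positive constant for small $\eta$. Otherwise, a limit of projections would be a solution of (1.3) with $\kappa\le0$.

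By (2.4), Proposition 4.1 applies with a fixed $t$. So $m$ is bounded below as $\eta\downarrow0$, and Lemma 3.2 completes the proof of (i).

### 5.2. Analyticity

The implicit function theorem was applied to the density of states by Acosta and Klein [2]. The next lemma lets us apply it at every point of $\mathscr L$.

**Lemma 5.1.** *If $\kappa\le0$, then $K^{-1}$ is not an eigenvalue of $T_1$ on $\mathscr X$.*

*Proof.* Suppose $KT_1f=f$, with $f\in\mathscr X$ real. Since $T_1$ preserves integrals, $\int f=0$. Let $W_f(z)=\int f(b)(b-z)^{-1}db$. For $\gamma(z)=1/(v-z)$, a change of variables and $\int f=0$ give

$$\gamma'(z)W_f(\gamma(z))=W_{(f\circ\gamma)\gamma'}(z).\tag{5.1}$$

Averaging over $v=w$ shows that $\Theta(z)=|W_f(z)|\operatorname{Im}z$ satisfies $\Theta\le K\mathscr T\Theta$.

Also $\Theta\le C_fhr$. This is immediate for $|z|\le1$, and follows from (5.1) with $v=0$ for $|z|>1$. Hence $\Theta/\psi\to0$ as $h\to0$, and $\Theta/\psi$ attains its maximum $\theta$ at some $z_0\in\mathbb H$.

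Suppose $\theta>0$. With positive probability $h(1/(w-z_0))$ is so small that $\Theta<\theta\psi$ there. So

$$\theta\psi(z_0)\le K\mathscr T\Theta(z_0)<\theta K\mathscr T\psi(z_0)=\theta e^\kappa\psi(z_0),$$

which is impossible. Thus $W_f=0$. Since $\operatorname{Im}W_f$ is a multiple of the Poisson integral of $f$, we get $f=0$. $\square$

Write the real equation as $p=\Phi(E,\eta,p)$ on $\{p\in\mathscr X:\int p=1\}$. The map $\Phi$ is polynomial in $p$, with coefficients continuous in $(E,\eta)$ and, by (1.1), analytic in $E$.

Let $E_0\in\mathscr L$, and let $p_0$ be its solution with $\kappa\le0$. The derivative of $\Phi$ in $p$ at $(E_0,0,p_0)$ is $KJ_1Q=KJ_1T_1J_1$. It has a compact power. So, by Lemma 5.1, the identity minus this derivative is invertible on $\{\int f=0\}$.

The implicit function theorem gives a branch $p(E,\eta)$ for $|E-E_0|<\delta$ and $0\le\eta<\delta$. It is continuous, analytic in $E$, and the only fixed point in an open ball around $p_0$.

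Let $p^*(E,\eta)$ be the projection of the law of $\Gamma(E+i\eta)$. By Lemma 2.1, it is continuous in $\mathscr X$ for $\eta>0$. By (i), $p^*(E_0,\eta)\to p_0$. So the set where $p^*=p$ is nonempty, open and closed in the connected set $(E_0-\delta,E_0+\delta)\times(0,\delta)$. Hence $p^*(E,\eta)\to p(E,0)$ for $|E-E_0|<\delta$.

Let $\mathscr O$ be the union of these intervals over $E_0\in\mathscr L$. Lemma 2.2(i) gives the analyticity of $\kappa(E)$ and $\sigma^2(E)$. Part (i) gives $\mathscr L=\{E\in\mathscr O:\kappa(E)\le0\}$. This proves (ii).

### 5.3. The spectrum

By Lemma 2.1, the set $\mathscr L$ is closed. We claim that $\kappa<0$ for all solutions when $|E|$ is large. In this paragraph, constants are uniform in $E\in\mathbb R$.

Since $\rho$ is bounded, $\mathbf E|w-b|^{-3/4}\le C$ and $\mathbf P\{|w+E|>v\}\le C/v$. So $T_{1/4}1\le C$, and $T_{1/4}1(b)\to0$ uniformly for $|b|\le|E|/2$ as $|E|\to\infty$. With $X=1/(w-b)$,

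$$T_{1/4}^21(b)\le o(1)\,\mathbf E|X|^{1/2}+C\,\mathbf E\big[|X|^{1/2};|X|>|E|/2\big]=o(1)$$

uniformly in $b$. Therefore $\lambda(\frac12)\le\lambda(\frac14)\to0$, which proves the claim.

The zeros of $\kappa(E)$ thus form a compact subset of $\mathscr O$. If there were infinitely many, $\kappa$ would vanish on a whole component of $\mathscr O$. That component would be bounded and contained in $\mathscr L$. Its endpoints would then lie in $\mathscr L\subset\mathscr O$, a contradiction. Since $\kappa$ vanishes on $\partial\mathscr L$, the set $\mathscr D$ is a finite union of bounded open intervals.

Let $E\in\mathscr L$ and $y\in\mathbb T$, and fix $n>|y|$. We look for a solution of $(H-E)v=\delta_y$ such that $v(x)$ is $\xi_x$ times the value at the parent of $x$ whenever $|x|\ge n$. This is a finite linear system. Its determinant is a nonzero polynomial in $(\omega_x)_{|x|<n}$, and these variables are independent of $(\xi_x)_{|x|=n}$.

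So the system is a.s. solvable, and $v\in\ell^2$ by Section 5.1. Hence $\sup_\eta\|(H-E-i\eta)^{-1}\delta_y\|<\infty$ a.s. The Simon–Wolff criterion [23] states that this bound, for almost every $E\in\mathscr L$ and every $y$, implies that the spectrum in $\mathscr L$ is a.s. pure point.

Finally, let $y$ be a child of $x$, and let $\Gamma_y$ be the Green function at the root of its subtree. The singular part of the spectral measure of $\delta_x$ is carried by the energies at which $\operatorname{Im}G(x,x;E+i0)=\infty$. By the Schur complement formula, $\operatorname{Im}\Gamma_y(E+i0)=0$ at such energies.

By (i), the set of $E\in\mathscr D$ with $\operatorname{Im}\Gamma_y(E+i0)=0$ is a.s. Lebesgue-null. It does not depend on $\omega_x$. By spectral averaging [23], the spectral measure of $\delta_x$, integrated in $d\omega_x$, is Lebesgue measure. So this set a.s. carries no spectral mass, and (iii) is proved. $\square$

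## 6. Proof of Theorem 1.2

### 6.1. Uniqueness for the smoothing transform

Consider the real solution at $E_c$, for which $\kappa=0$, and write $f=f_{1/2}$. Call a solution of (1.6) *admissible* if it has this first marginal, $\mathscr Y>0$, and $\mathbf E\mathscr Y^s<\infty$ for $0<s<\frac12$.

**Proposition 6.1.** *Two admissible solutions differ only by a constant multiple of $\mathscr Y$.*

We use the Markov chain $(X_n,\tau_n)$, where $(X_n)$ has the transitions from the proof of Lemma 2.2 with $a=\frac12$, and $\tau_n=\tau_0+A_n$. With $b'=1/(w-b)$, its kernel is

$$P\Phi(b,\tau)=K\,\mathbf E\Big[\frac{|b'|f(b')}{f(b)}\,\Phi\Big(b',\ \tau+\log\frac{b'^2\langle b\rangle^2}{\langle b'\rangle^2}\Big)\Big].$$

**Lemma 6.2.** *If $|\Phi|\le1$, then*
$$|P^n\Phi(b,\tau)-P^n\Phi(\tilde b,\tilde\tau)|\lesssim(1+|\tau-\tilde\tau|)\,n^{-1/2}.$$

*Proof.* Given $X_0=b$, the density of $1/X_1$ at $v$ is comparable to $\langle b\rangle\langle v\rangle^{-1}\langle b+v\rangle^{-2}$. So the increments of $\tau$ have uniformly bounded means in absolute value. Also, with probability at least $c$, $|X_1|\le1$ and $|\tau_1-\tau_0|\le C$.

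Given such an $X_1$, the pair $(X_2,X_3)$ has a density bounded below on compact subsets of $(\mathbb R\setminus\{0\})^2$. Hence $P^3((b,\tau),\cdot)$ dominates $c$ times the uniform law on $[1,2]\times[\tau-1,\tau+1]$.

Split time into blocks of three steps, and call a block good if it is drawn from this uniform part. Run two chains with the same good blocks. Their first coordinates can be matched at the first good block. At that time, their second coordinates differ by $|\tau-\tilde\tau|+O(1)$ in mean.

From then on, couple everything except the uniform increments of $\tau$ in good blocks. A sum of $k$ such increments and its shift by $d$ are within $C|d|k^{-1/2}$ in total variation. The number of good blocks is binomial with mean of order $n$, and the lemma follows. $\square$

*Proof of Proposition 6.1.* To an admissible solution, associate the measure

$$\mu(\Phi)=\int_0^\infty\mathbf E\Big[f(\xi)(1-e^{-\theta\mathscr Y})\,\Phi\big(\xi,-\log(\theta\langle\xi\rangle^2)\big)\Big]\theta^{-3/2}d\theta.$$

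It satisfies $\mu(\tau\le v)\lesssim e^{v/2}$.

Insert (1.6) and rescale $\theta$ by $\xi'^2$. Replacing $1-e^{-\theta\sum_j\mathscr Y_j}$ by the larger quantity $\sum_j(1-e^{-\theta\mathscr Y_j})$ then turns $\mu$ into $\mu P$. Thus $\mu P=\mu+\nu$, where $\nu$ is a positive measure of mass

$$\mathfrak a=2\sqrt\pi\;\mathbf E\big[g_{1/2}(\widehat\xi)N(\mathscr Y_1,\dots,\mathscr Y_K)\big]\in(0,\infty).$$

For small $\varepsilon>0$, put $a=\frac12-\varepsilon$ and $e_\varepsilon(b,\tau)=e^{-\varepsilon\tau}F_a(b)/F_{1/2}(b)$. Then $Pe_\varepsilon=K\lambda(a)e_\varepsilon$. Also $\mu(e_\varepsilon)$ is a multiple of $\mathbf E[f_a(\xi)\mathscr Y^a]$, so it is finite. By dominated convergence,

$$(K\lambda(a)-1)\mu(e_\varepsilon)=\nu(e_\varepsilon)\to\mathfrak a.$$

Since $K\lambda(a)-1\sim\sigma^2\varepsilon^2/2$, the continuity theorem for Laplace transforms [13] gives

$$\varepsilon^2\mu(\varepsilon\tau\in ds)\to\frac{2\mathfrak a}{\sigma^2}\,s^+ds\quad\text{vaguely},\qquad\varepsilon^2\mu(e^{-\varepsilon\tau/2})\text{ is bounded}.\tag{6.1}$$

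Take two admissible solutions. Multiplying $\mathscr Y$ by $c$ multiplies $\mathfrak a$ by $c^{1/2}$, so we may assume that they have the same $\mathfrak a$. Let $\mu_1,\mu_2$ be their measures, and put $\chi=\mu_1-\mu_2$. We first show that

$$|\chi|(e_\varepsilon)=o(\varepsilon^{-2}).\tag{6.2}$$

Fix $\delta\in(0,1)$ and let $n=\lfloor\delta\varepsilon^{-2}\rfloor$. Let $\Phi$ be the sign of $\chi$ on $\{\tau\le1/\varepsilon\}$, and zero elsewhere. Iterating $\mu_iP=\mu_i+\nu_i$ gives

$$|\chi|(\tau\le1/\varepsilon)\le|\chi(P^n\Phi)|+2n\mathfrak a.$$

Since $|\Phi|\lesssim e_\varepsilon$ and $(K\lambda(a))^n\lesssim1$, we have $|P^n\Phi|\lesssim\min(1,e^{-\varepsilon\tau})$.

By Lemma 6.2 and the Arzelà–Ascoli theorem, every sequence $\varepsilon\to0$ has a subsequence along which $P^n\Phi(b,s/\varepsilon)$ converges to a continuous function of $s$ alone. The convergence is uniform in $b$ and locally uniform in $s$. So (6.1) gives $\varepsilon^2\chi(P^n\Phi)\to0$. Letting $\delta\to0$, we get $|\chi|(\tau\le v)=o(v^2)$, and (6.2) follows.

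Now let $\phi_i(b,\theta)$ be the conditional Laplace transform of $\mathscr Y$ given $\xi=b$, for the $i$th solution. Put $d=|\phi_1-\phi_2|$ and $\phi^*=\max(\phi_1,\phi_2)<1$. By (1.6),

$$d(\xi',\theta)\le\mathbf E\Big[\sum_jd(\xi_j,\theta\xi'^2)\prod_{k\ne j}\phi^*(\xi_k,\theta\xi'^2)\,\Big|\,\xi'\Big].$$

Multiply by $f_a(\xi')\theta^{-a-1}$, integrate in $\theta$, and take expectations. This yields

$$K\int_0^\infty\mathbf E\big[g_a(\widehat\xi)\,d(\xi_1,\theta)\,(1-\phi^*(\xi_2,\theta))\big]\theta^{-a-1}d\theta\le(K\lambda(a)-1)\,|\chi|(e_\varepsilon).$$

The right-hand side tends to $0$ by (6.2). By Fatou's lemma, $d=0$ almost everywhere. $\square$

### 6.2. Identification of the limit

Let $E\to E_c$ in $\mathscr D$. By Theorem 1.1, the law of $\Gamma(E+i0)$ is a complex solution with $\eta=0$ and $m>0$. Its projection is $p(E,0)$, and $0<\kappa(E)\to0$.

Put $t=t_*$ and $\ell=\pi/t$. By (4.3), it suffices to prove the theorem with the norming $e^\ell$.

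By Proposition 4.2 and Lemma 3.2, the variables $\ell+\log Y$ are tight, and $\mathbf E(e^\ell Y)^s$ is bounded for each $0<s<\frac12$. Let $(\xi,\mathscr Y)$ be a limit point of $(\operatorname{Re}\Gamma,e^\ell Y)$. Passing to the limit in (1.2) and in $Y=|\Gamma|^2\sum_jY_j$ shows that it is an admissible solution. By Proposition 6.1, only its scale remains to be determined.

Take $m'=e^{-\ell}$ in (4.8), so that the sine vanishes. For $y=e^{-\ell}u$, we have $y^{\pm it}\to-1$ and $\sin(t\log(1/y))/t\to\log u$. So (4.7) and dominated convergence give

$$e^{\ell/2}\mathscr G(b,e^{-\ell}u)\to u^{1/2}\big(2g_{1/2}(b)\log u-k(b)\big)$$

locally uniformly. Here $g_{1/2}$ is taken at $E_c$, and $k$ is a bounded continuous function depending only on the real solution at $E_c$.

By (4.4) and $\mathbf P\{u_{(2)}>v\}\lesssim v^{-4/5}$, we may pass to the limit in (4.6) after multiplying by $e^{\ell/2}$. Write $N_1=\Delta\chi$ for $\chi(u)=u^{1/2}\log u$. We obtain

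$$\mathbf E\big[2g_{1/2}(\widehat\xi)N_1(\mathscr Y_1,\dots,\mathscr Y_K)-k(\widehat\xi)N(\mathscr Y_1,\dots,\mathscr Y_K)\big]=0.\tag{6.3}$$

Multiplying $\mathscr Y$ by $c$ replaces $N$ by $c^{1/2}N$, and $N_1$ by $c^{1/2}(N_1+N\log c)$. Since $\mathbf E[g_{1/2}(\widehat\xi)N]>0$, at most one multiple of an admissible solution satisfies (6.3). The limit point is therefore unique, and Theorem 1.2 is proved. $\square$

## 7. Some questions

Theorem 1.2 gives the exponent $\frac12$ in $|E-E_c|$ at every simple zero of $\kappa$.

**Question 7.1.** *For Gaussian or Cauchy potentials, are the zeros of $\kappa$ simple, outside a discrete set of disorder strengths?*

Assumption (1.1) enters through the two-sided bounds of Lemma 2.1, the support argument in Proposition 4.1, and the analyticity in Section 5.2.

**Question 7.2.** *Do Theorems 1.1 and 1.2 hold for the uniform distribution?*

The weights in (1.6) are the squares of boundary-case weights. For single-type walks, the solutions of such an equation are mixtures of $\frac12$-stable laws (Alsmeyer, Biggins and Meiners [7]). This suggests the following description of the limit, which we have not proved.

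**Conjecture 7.3.** *At a mobility edge, the derivative martingale of the multitype walk $(V(x))$ has a positive limit $D_\infty$. For some $c>0$,*
$$\mathbf Ee^{-\theta\mathscr Y}=\mathbf E\exp(-c\,\theta^{1/2}D_\infty),\qquad\theta\ge0.$$

## References

[1] Abou-Chacra, R., Anderson, P. W. and Thouless, D. J. (1973). A selfconsistent theory of localization. *J. Phys. C* **6** 1734–1752.

[2] Acosta, V. and Klein, A. (1992). Analyticity of the density of states in the Anderson model on the Bethe lattice. *J. Stat. Phys.* **69** 277–305.

[3] Aggarwal, A. and Lopatto, P. (2025). Mobility edge for the Anderson model on the Bethe lattice. Preprint.

[4] Aïdékon, E. and Shi, Z. (2014). The Seneta–Heyde scaling for the branching random walk. *Ann. Probab.* **42** 959–993.

[5] Aizenman, M. (1994). Localization at weak disorder: some elementary bounds. *Rev. Math. Phys.* **6** 1163–1182.

[6] Aizenman, M. and Warzel, S. (2013). Resonant delocalization for random Schrödinger operators on tree graphs. *J. Eur. Math. Soc.* **15** 1167–1222.

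[7] Alsmeyer, G., Biggins, J. D. and Meiners, M. (2012). The functional equation of the smoothing transform. *Ann. Probab.* **40** 2069–2105.

[8] Bapst, V. (2014). The large connectivity limit of the Anderson model on tree graphs. *J. Math. Phys.* **55** 092101.

[9] Biggins, J. D. and Kyprianou, A. E. (2005). Fixed points of the smoothing transform: the boundary case. *Electron. J. Probab.* **10** 609–631.

[10] Birkhoff, G. (1957). Extensions of Jentzsch's theorem. *Trans. Amer. Math. Soc.* **85** 219–227.

[11] Dekking, F. M. and Host, B. (1991). Limit distributions for minimal displacement of branching random walks. *Probab. Theory Related Fields* **90** 403–426.

[12] Efetov, K. B. (1987). Density–density correlator in a model of a disordered metal on a Bethe lattice. *Sov. Phys. JETP* **65** 360–370.

[13] Feller, W. (1971). *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed. Wiley, New York.

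[14] Gantert, N., Hu, Y. and Shi, Z. (2011). Asymptotics for the survival probability in a killed branching random walk. *Ann. Inst. Henri Poincaré Probab. Stat.* **47** 111–129.

[15] Hu, Y. and Shi, Z. (2009). Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees. *Ann. Probab.* **37** 742–789.

[16] Kato, T. (1976). *Perturbation Theory for Linear Operators*, 2nd ed. Springer, Berlin.

[17] Klein, A. (1998). Extended states in the Anderson model on the Bethe lattice. *Adv. Math.* **133** 163–184.

[18] Miller, J. D. and Derrida, B. (1994). Weak-disorder expansion for the Anderson model on a tree. *J. Stat. Phys.* **75** 357–388.

[19] Mirlin, A. D. and Fyodorov, Y. V. (1991). Localization transition in the Anderson model on the Bethe lattice: spontaneous symmetry breaking and correlation functions. *Nuclear Phys. B* **366** 507–532.

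[20] Poudevigne, R. and Wildemann, P. (2024). $\mathbb H^{2|2}$-model and vertex-reinforced jump process on regular trees: infinite-order transition and an intermediate phase. *Comm. Math. Phys.* **405**.

[21] Tikhonov, K. S. and Mirlin, A. D. (2019). Critical behavior at the localization transition on random regular graphs. *Phys. Rev. B* **99** 214202.

[22] Zirnbauer, M. R. (1986). Localization transition on the Bethe lattice. *Phys. Rev. B* **34** 6394–6408.

[23] Simon, B. and Wolff, T. (1986). Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. *Comm. Pure Appl. Math.* **39** 75–90.
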